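\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{center}
{\Large\bfseries Avalanches of the tropical sandpile:\\[3pt]
conformal invariance and a power law}\par
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The tropical sandpile was proposed as a continuous model of self-organized criticality, with a power law for avalanche sizes supported by simulations. We find the limiting avalanche law for uniform sampling in any bounded convex planar domain. Given the current tropical curve, the marked edges form a weighted uniform spanning forest on its cells, and an avalanche is exactly one tree of this forest. Along a set of times of density one, the forest converges to the continuum wired uniform spanning tree, in the conformal structure defined by the Hessian of the Monge--Amp\`ere limit. It follows that the size of a typical avalanche converges in law. The limiting probability of a size at most $s$ is comparable to $s^{2/3}$ in every convex polygon, and to $s^{1/2}$ in every smooth domain of positive curvature.
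\end{abstract}

\section{The avalanche limit}\label{sec:1}

This paper determines the limiting law of avalanches in the tropical sandpile and computes its exponent. Let $\Omega\subset\R^2$ be a bounded open convex domain, scaled to have area one. Following Kalinin, Lupercio, Serrano and Shkolnikov~\cite{KLSS}, call a continuous concave function on $\overline\Omega$ a \emph{roof} if it vanishes on $\partial\Omega$ and, near each interior point, is a finite minimum of affine functions with slopes in $\Z^2$. Among the roofs with a corner at each point of a finite set $P\subset\Omega$, one is smallest. We call it $F_P$ and call the points of $P$ \emph{marks}.

Drop independent uniform marks $X_1,X_2,\ldots$ and put $F_N=F_{\{X_1,\ldots,X_N\}}$. By \cite[Theorem~6.2]{KLSS}, almost surely
\begin{equation}\label{eq:MA}
 N^{-1/2}F_N\longrightarrow u\quad\text{uniformly on }\overline\Omega,
 \qquad \det(-D^2u)=1,\quad u|_{\partial\Omega}=0,
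\end{equation}
where $u$ is the concave Aleksandrov solution.

This describes the accumulated effect of many marks. An avalanche is the effect of one. The operator $G_p$ does nothing to a roof with a corner at $p$; otherwise it raises the plane lying over $p$ until a corner appears there. Applying $G_{X_1},\ldots,G_{X_{N+1}}$ cyclically carries $F_N$ to $F_{N+1}$. The \emph{size} of this avalanche, as defined in~\cite{Kal18}, and its \emph{area} are
\[
 s_{N+1}=\frac{\#\{i\le N+1: G_{X_i}\text{ acts nontrivially at least once}\}}{N+1},
 \qquad A_{N+1}=\bigl|\{F_{N+1}>F_N\}\bigr|.
\]
The central conjecture of~\cite{Kal18} is that the histogram of the sizes follows a power law.

\subsection*{The limit theorems}
The function $u$ is smooth in $\Omega$, and $g=-D^2u$ is a Riemannian metric. Section~\ref{sec:3} constructs a conformal diffeomorphism $\Phi$ from $(\Omega,g)$ onto the unit disk $\D$. For an ellipse it is affine. In the coordinate $\Phi$, the limit is described by the following object, which is the scaling limit of the wired uniform spanning tree of the square lattice~\cite{Sch00,LSW}.

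\begin{definition}[The continuum forest]\label{def:forest}
Let $z_1,\ldots,z_k\in\D$ be distinct, and put $D_1=\D$. Given $D_j$, let $\gamma_j$ be a radial $\SLE_2$ in $D_j$ aimed at $z_j$, started from a prime end chosen by harmonic measure seen from $z_j$. Put $D_{j+1}=D_j\setminus\gamma_j$. If $\gamma_j$ starts on an earlier curve $\gamma_i$, place $j$ in the block of $i$; otherwise $j$ opens a new block. The resulting random partition of $\{1,\ldots,k\}$ is $\Pi(z_1,\ldots,z_k)$.
\end{definition}

\begin{theorem}[The avalanche limit]\label{thm:main}
For every $\Omega$ there is a set $\mathcal N$ of positive integers, of natural density one, along which $s_{N+1}$ and $A_{N+1}$ both converge in law to the same random variable $\A\in[0,1]$. Its moments are
\begin{equation}\label{eq:moments}
 \E\A^k=\int_{\Omega^{k+1}}
 \PP\bigl(\Pi(\Phi(x_0),\ldots,\Phi(x_k))\text{ has one block}\bigr)\,dx_0\cdots dx_k .
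\end{equation}
In particular, for every continuous $f$,
\[
 \frac1M\sum_{N=1}^M\E f(s_N)\longrightarrow\E f(\A)\qquad(M\to\infty).
\]
\end{theorem}
\begin{proof}
Take $\mathcal N$ from Proposition~\ref{prop:count}. Every infinite subset of $\mathcal N$ has a subsequence along which $(F_N)$ is almost surely regular, in the sense of Definition~\ref{def:regular}. Corollary~\ref{cor:sizes} gives convergence of the conditional laws along that subsequence. Take expectations.
\end{proof}

\begin{theorem}[The power law]\label{thm:power}
Put $\beta=2/3$ if $\Omega$ is a convex polygon, and $\beta=1/2$ if $\partial\Omega$ is $C^\infty$ with positive curvature. There are constants $0<c<C<\infty$, depending on $\Omega$, such that
\[
 c\,s^\beta\le\PP(\A\le s)\le C\,s^\beta\qquad(0<s\le1).
\]
\end{theorem}

The proof is in Section~\ref{sec:6}. On a log--log histogram with wide geometric bins, the density therefore has slope $-1/3$ in the square and $-1/2$ in the disk. The exponent depends on the boundary because every avalanche reaches the boundary. The underlying convergence of the forest and its branches is Theorem~\ref{thm:forest}.

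We do not know whether $\mathcal N$ can be taken to contain all integers, and we prove convergence of the histogram only in expectation. The experiments in~\cite{Kal18} place the marks on a finite grid, where coincidences excluded below do occur, and they report a steeper slope. Our theorems concern continuously distributed marks and make no claim about that regime.

\subsection*{Why a spanning tree appears}
A generic mark lies on the wall between two cells of the roof. Joining these two cells for every mark gives a forest rooted at the boundary. We change variables from the marks to the heights of the planes. Once the heights are fixed, each mark is free to slide along its wall. The forest therefore has conditional probability proportional to a product of lattice lengths of walls. It is a weighted uniform spanning forest.

These weights make the associated random walk a martingale in the space of slopes. Together with \eqref{eq:MA}, they force it to converge inside $\Omega$ to the Brownian motion of $g$.

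The main difficulty is at the boundary, where \eqref{eq:MA} does not control the weights. The walk might be reflected there, or might slide along the boundary and merge different trees. We exclude both by counting. Each avalanche raises exactly one new slope, and this slope is distributed as the endpoint of the walk. The accumulated set of raised slopes is known from \eqref{eq:MA}. This gives the time average of a strictly convex function of the endpoint, and the answer equals its Brownian value. Any additional motion of the martingale would make it larger.

\subsection*{Earlier work}
The operators $G_p$ are due to Kalinin and Shkolnikov~\cite{KS18}, and the model was introduced in~\cite{Kal18}. For rational polygons, the tree formed by generic marks was found by Kalinin and Prieto~\cite{KP23} and, in dual form, in \cite[Theorem~3.8]{KLSS}. Our Proposition~\ref{prop:forest} uses the lowering argument of the latter paper. The idea of moving a connected block of planes during an avalanche appears in the algorithm of~\cite{KS22}. Shkolnikov and Varypaev study fluctuations of the one-dimensional model~\cite{SV26}. For the lattice sandpile, spanning trees enter through the burning bijection and give bounds on avalanche exponents; see~\cite{BHJ17}.

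Our change of variables has relatives in Dempster's simplex model~\cite{Dem66} and in random assignment. Mordant uses charts indexed by shortest-path trees~\cite{Mor26}, and Xu finds a Dirichlet law for masses of Laguerre cells~\cite{Xu26}. Caracciolo, Sicuro and Sportiello study spanning trees in the Euclidean assignment problem and their conjectural relation to $\SLE_2$~\cite{CSS26}.

Our network is a Tutte embedding whose Maxwell--Cremona potential is dual to the roof. Basok, Chelkak, Laslier and Russkikh proved that harmonic functions on such embeddings converge to solutions of the linearized Monge--Amp\`ere equation~\cite{BCLR}. Section~\ref{sec:3} proves the smooth case we need by an energy argument in the spirit of~\cite{GJN20}. The passage from random walk to $\SLE_2$ is due to Lawler, Schramm and Werner~\cite{LSW} and, for general planar graphs, Yadin and Yehudayoff~\cite{YY11}. Appendix~\ref{sec:A} adapts their argument to our sequence of graphs.

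\subsection*{Notation and conventions}
We write $d(x)=\operatorname{dist}(x,\partial\Omega)$, and $B(z,\rho)$ for a disk. The symbol $|\cdot|$ denotes area, length or cardinality according to context. Constants may depend on $\Omega$, and $\asymp$ means equality up to such constants. Curves converge uniformly up to reparametrization, and compact sets converge in the Hausdorff metric. We use the standard facts that radial $\SLE_2$ is a simple curve ending at its target, meets the boundary only at its start, and almost surely misses any other given point~\cite{LSW,RS05}.

\section{The forest determined by the marks}\label{sec:2}

This section contains exact statements for fixed $N$. We characterize the least roof by a forest, identify an avalanche with one tree, and compute the law of the forest.

For $m\in\Z^2$ put $b_m=-\min_{\overline\Omega}m\cdot x$. Given coefficients $a=(a_m)$ with $a\ge b$, put $\ell_m(x)=a_m+m\cdot x$ and $f_a=\min_m\ell_m$. The minimum is locally finite in $\Omega$, since
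\begin{equation}\label{eq:finite}
 \ell_m(x)\ge|m|\,d(x).
\end{equation}
A slope is \emph{active} at $x$ if $\ell_m(x)=f_a(x)$. Corners are the points with at least two active slopes. The \emph{cell} $C_m$ is the convex set where $m$ is active. The \emph{wall} $W_{mn}$ is the set where exactly $m$ and $n$ are active. A slope is \emph{raised} if $a_m>b_m$, and is a \emph{root} otherwise. Let $S(a)$ be the set of raised slopes.

We use three facts from~\cite{KS18}; see also \cite[Section~2 and Appendix~C]{KLSS}.
\begin{itemize}
\item Every roof $f$ equals $f_a$ for its canonical coefficients $a_m=\max_{\overline\Omega}(f-m\cdot x)$.
\item A nontrivial $G_p$ raises the canonical coefficient of the unique slope active at $p$ until there is a tie, and changes no other. If $P\subset Q$, cyclic application of the $G_p$, $p\in Q$, to $F_P$ converges uniformly to $F_Q$.
\item The function $D_\Omega=\min_{m\ne0}(b_m+m\cdot x)$ is a roof.
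\end{itemize}
If $S(a)$ is finite, then $0\le f_a\le jD_\Omega$ for a large integer $j$, so $f_a$ is a roof.

Call $P=\{p_1,\ldots,p_N\}$ \emph{generic} if $\sum_iw_i\cdot p_i\ne b_m-b_n$ for all $m,n\in\Z^2$ and all $w_i\in\Z^2$ not all zero. Our random marks are almost surely generic. A \emph{forest} on a finite set $S\subset\Z^2$ is a map $\pi:S\to\Z^2$ whose iterates take every element out of $S$. Its edges $\{m,\pi(m)\}$ divide $\Z^2$ into trees. Each tree contains exactly one slope outside $S$, and may consist of that slope alone.

\begin{proposition}[The marked forest]\label{prop:forest}
Let $P$ be generic and $a\ge b$. Then $a$ is the canonical coefficient vector of $F_P$ if and only if there are a bijection $m\mapsto p_m$ from $S(a)$ to $P$ and a forest $\pi$ on $S(a)$ such that $p_m\in W_{m\pi(m)}$ for all $m\in S(a)$. The bijection and the forest are unique.
\end{proposition}
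\begin{proof}
\emph{Necessity.} Form a bipartite graph by joining each mark to its active slopes, and identify all roots to one vertex $*$. A cycle would give distinct marks $p_1,\ldots,p_j$ and slopes $m_{i-1}\ne m_i$ active at $p_i$, where $m_0$ and $m_j$ are equal or are both roots. Adding the ties gives $\sum_i(m_i-m_{i-1})\cdot p_i=b_{m_0}-b_{m_j}$. Genericity excludes this.

There is no finite nonempty $\Lambda\subset S(a)$ such that every mark has either zero or at least two active slopes in $\Lambda$. Otherwise we could lower the coefficients in $\Lambda$ by one small amount. This preserves $a\ge b$ and every marked corner. It strictly lowers the roof somewhere, because canonical planes touch the roof.

A component avoiding $*$ would supply such a set. Hence the graph is a tree, which we root at $*$. If a mark had two children, the slopes descending from it would supply such a set too. Thus each mark has one child $m$ and one parent $\pi(m)$. This gives the bijection and the forest. Both are determined by the rooted tree.

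\emph{Sufficiency.} Let $a'$ be the canonical vector of $F_P$. The roof $f_a$ has a corner at every mark, so $b\le a'\le a$. Suppose $\max(a-a')>0$, and let $\Lambda\subset S(a)$ be the set of maximizers. For $m\in\Lambda$, the slopes active at $p_m$ for $a'$ are those of $\{m,\pi(m)\}\cap\Lambda$. Since $p_m$ is a corner of $F_P$, we get $\pi(\Lambda)\subset\Lambda$. This is impossible in a forest.
\end{proof}

Write $S_N$ and $\pi_N$ for the raised set and the forest of $F_N$. Thus $|S_N|=N$.

\begin{proposition}[An avalanche is one tree]\label{prop:avalanche}
Almost surely a single slope $m_0$ of $F_N$ is active at $X_{N+1}$. Let $T$ be its tree, with root $m_*$. The avalanche increases exactly the coefficients indexed by $T$, and
\[
 S_{N+1}=S_N\cup\{m_*\},\qquad
 s_{N+1}=\frac{|T|}{N+1},\qquad A_{N+1}=\sum_{m\in T}|C_m|.
\]
\end{proposition}
\begin{proof}
The corner locus has area zero, so $m_0$ is unique. Let $\Lambda$ be the set of slopes whose coefficients increase. It contains $m_0$, since $X_{N+1}$ becomes a corner. If it contained exactly one end of a forest edge, the other end would become the only active slope at the mark of that edge. Hence $\Lambda$ is a union of trees. Each contributes its root to $S_{N+1}\setminus S_N$, which has one element. So $\Lambda=T$, and the formula for the area follows.

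Marks of other trees remain corners throughout the avalanche, so their operators never act. Assign $X_{N+1}$ to $m_0$. To every other $m\in T$, assign the mark of the edge leading from $m$ toward $m_0$. Initially each $m\in T$ is active at its assigned mark. While this holds, an operator can raise only the slope assigned to its mark, and doing so preserves the property. Every slope of $T$ is raised at some step. Hence exactly $|T|$ operators act.
\end{proof}

Define the \emph{conductance} of a wall by
\[
 c_{mn}=c_{mn}(a)=\frac{|W_{mn}|}{|m-n|}.
\]

\begin{theorem}[The exact law]\label{thm:law}
Let $|S|=N$, let $\pi$ be a forest on $S$, and let $E\subset\prod_{m\in S}(b_m,\infty)$ be Borel. Then, with $a=b$ outside $S$,
\[
 \PP\bigl(S_N=S,\ \pi_N=\pi,\ (a_m)_{m\in S}\in E\bigr)
 =N!\int_E\prod_{m\in S}c_{m\pi(m)}(a)\,da .
\]
In particular, given $F_N$, the forest equals $\pi$ with probability proportional to $\prod_{m\in S_N}c_{m\pi(m)}$.
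\end{theorem}
\begin{proof}
Fix one of the $N!$ labellings of the marks by $S$. The equations
\[
 a_m-a_{\pi(m)}=(\pi(m)-m)\cdot p_m\qquad(m\in S)
\]
determine $a$ from the marks. Let $t_m$ be the coordinate of $p_m$ perpendicular to $\pi(m)-m$. If $S$ is ordered from the roots outward, the affine map $(a_m)\mapsto(a_m-a_{\pi(m)})$ is triangular with determinant one. Therefore
\[
 \prod_m dp_m=\prod_m\frac{da_m\,dt_m}{|m-\pi(m)|}.
\]
By Proposition~\ref{prop:forest}, the event with this labelling is, up to a null set, that $a\in E$ and $p_m\in W_{m\pi(m)}(a)$ for all $m$. For fixed $a$, this restricts each $t_m$ separately to a set of length $|W_{m\pi(m)}|$. Integrate over the $t_m$.
\end{proof}

The cell of a raised slope is a compact polygon in $\Omega$, because its plane is positive on $\overline\Omega$. Almost surely, all but finitely many of its boundary points lie in walls. Indeed, three slopes active along a segment would impose one of countably many linear conditions on $(a_m)_{m\in S}$, and this vector has a density.

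The \emph{walk} $(Z_k)$ jumps from $m\in S_N$ to $n$ with probability proportional to $c_{mn}$. It stops at the time $\tau$ when it reaches a root. The outward normal of $C_m$ along $W_{mn}$ is $\nu=(m-n)/|m-n|$, so
\begin{equation}\label{eq:martingale}
 \sum_nc_{mn}(m-n)=\int_{\partial C_m}\nu=0 .
\end{equation}
Thus $Z$ is a martingale.

By Theorem~\ref{thm:law} and Wilson's theorem~\cite{Wil96}, the forest given $F_N$ may be sampled as follows. From the vertices in any order, run independent walks until they reach a root or an earlier path, and erase their loops. In particular the root of the tree containing $Z_0$ has the law of $Z_\tau$.

\section{Random walk on the cells}\label{sec:3}

We now show that the walk converges to Brownian motion away from the boundary. The argument is deterministic. Call a sequence of roofs $F_N$, indexed by an infinite set of integers, \emph{convergent} if it satisfies \eqref{eq:MA} and each roof has the almost sure properties of Section~\ref{sec:2}. Fix such a sequence.

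By interior regularity for the planar Monge--Amp\`ere equation~\cite{Fig17}, $u$ is smooth and $g=-D^2u$ is positive definite. Hence $\nabla u$ is an area-preserving diffeomorphism onto an open set $\Omega^*$. The classical map $\zeta=x_1-i\,\partial_2u$ is injective and satisfies $|d\zeta|^2=(-\partial_{22}u)\,g$. Its image is a simply connected domain in a strip. Composing with a Riemann map defines $\Phi:\Omega\to\D$; put $\Psi=\Phi^{-1}$.

Since $\det g=1$, the Laplace--Beltrami operator is $\Delta_g=\operatorname{div}(g^{-1}\nabla\,\cdot)$. The cofactor matrix $g^{-1}$ has divergence-free rows. Consequently
\begin{equation}\label{eq:harmonic}
 \Delta_gx_i=0,\qquad\Delta_g\partial_iu=0,\qquad\Delta_gu=-2 .
\end{equation}

Put $y_m=m/\sqrt N$. Draw the vertex $m$ at the centroid of $C_m$, and draw each possible step of the walk as two segments meeting at the midpoint of the wall. This is a plane graph. We transport it to $\D$ by $\Phi$ and regard the walk as a curve there.

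\begin{lemma}[Interior cells]\label{lem:cells}
Let $K\subset\Omega$ be compact. The cells meeting $K$ have diameters tending to zero, and their slopes are raised for large $N$. On these cells $y_m-\nabla u\to0$ uniformly, and their walls satisfy
\[
 \sum|W_{mn}|\,|y_m-y_n|\le C_K .
\]
The centroid of the cell of a uniformly chosen element of $S_N$ converges in law to a uniform point of $\Omega$.
\end{lemma}
\begin{proof}
Supporting slopes of concave functions converge locally uniformly to the gradient of a $C^1$ limit. Apply this on a compact neighborhood of $K$. Since $\nabla u$ is injective and cells are convex, the diameters tend to zero. The plane of a root vanishes at a boundary point, so by concavity its cell, if nonempty, reaches $\partial\Omega$. The displayed sum is at most the mass of $-\Delta(N^{-1/2}F_N)$ near $K$, which is bounded by testing against a smooth cutoff.

Suppose $y_m$ lies in a fixed compact subset of $\Omega^*$. For large $N$, the maximum of $F_N-m\cdot x$ is attained near $(\nabla u)^{-1}(y_m)$. So $m$ is active there and is raised. Since $|S_N|=N$ and $|\Omega^*|=1$, the points $y_m$, $m\in S_N$, equidistribute in $\Omega^*$. Pull back by $\nabla u$.
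\end{proof}

\begin{proposition}[Harmonic functions]\label{prop:harmonic}
Let $h$ be harmonic in $\D$ and $r<1$. Let $I_N$ be sets of vertices in $r\D$, and start the walk at $v_N\in I_N$. If $v_N'$ is its first vertex outside $I_N$, then $\E h(v_N')-h(v_N)\to0$.
\end{proposition}
\begin{proof}
\emph{Compare two flows.} Put $H=h\circ\Phi$. The field $V=g^{-1}\nabla H$ is divergence free. Its fluxes $\theta_{mn}=\int_{W_{mn}}V\cdot\nu$ therefore satisfy $\sum_n\theta_{mn}=0$ for $m\in I_N$. Put $h_m=H((\nabla u)^{-1}y_m)$. The gradient of $H\circ(\nabla u)^{-1}$ at $\nabla u(x)$ is $-V(x)$. The mean value theorem and Lemma~\ref{lem:cells} give, uniformly on edges meeting $I_N$,
\[
 c_{mn}(h_n-h_m)=\theta_{mn}+o(1)|W_{mn}| .
\]
Let $q$ be harmonic for the walk on $I_N$ and equal to $h_m$ elsewhere. Put $e_m=q_m-h_m$, which vanishes outside $I_N$. Both $\theta_{mn}$ and $c_{mn}(q_n-q_m)$ have zero sum against the increments of $e$. Hence, summing over edges,
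\[
 \sum c_{mn}(e_n-e_m)^2\le o(1)\sum|W_{mn}|\,|e_n-e_m|.
\]
Multiply by $\sqrt N$, and note that $\sqrt N\,c_{mn}=|W_{mn}|/|y_m-y_n|$. By Cauchy--Schwarz and Lemma~\ref{lem:cells},
\[
 \Bigl(\sum|W_{mn}|\,|e_n-e_m|\Bigr)^2\le C\sum\frac{|W_{mn}|}{|y_m-y_n|}(e_n-e_m)^2 .
\]
The walk depends only on ratios of conductances; in the first two displays of this proof, $c_{mn}$ is to be read in the normalization $|W_{mn}|/|y_m-y_n|$. The last two displays then give
\begin{equation}\label{eq:BV}
 \sum|W_{mn}|\,|e_n-e_m|\longrightarrow0 .
\end{equation}

\emph{Pass to uniform convergence.} Suppose $e_{m_0}>\eps$. The maximum principle gives a path from $m_0$ to the complement of $I_N$ along which $q\ge q_{m_0}$. Along it, $e\ge\eps/2$ until $h_m$ has increased by more than $\eps/2$. This must happen, since $e=0$ at the end. By uniform continuity of $H$, we obtain a connected union of cells, of diameter at least some $\rho(\eps)>0$, on which $e\ge\eps/2$.

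One coordinate projection of this union has length at least $\rho/2$. Almost every line over that projection passes through walls from the union to the region where $e=0$. Integrating over these lines bounds the sum in \eqref{eq:BV} below by $\eps\rho/4$, a contradiction. The same holds for $-e$. Finally, $h_m$ differs by $o(1)$ from the value of $h$ at the vertex $m$.
\end{proof}

\begin{theorem}[Interior invariance principle]\label{thm:BM}
Let $r<1$, and let vertices $v_N$ tend to $z\in r\D$. The walk from $v_N$, stopped on the circle of radius $r$, converges in law to planar Brownian motion from $z$ stopped there.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:harmonic} to harmonic polynomials and the vertices of $B(v_N,\eps)$. The exit point converges to a uniform point of $\partial B(z,\eps)$. By the Markov property, the successive exit points from disks of radius $\eps$, each centered at the preceding point, converge to the same chain for Brownian motion. Between these points, each curve stays within $\eps+o(1)$ of the center. The curves can thus be coupled to distance $3\eps$, with probability tending to one, until they have left a disk slightly larger than $r\D$. Let $\eps\to0$, and use that Brownian motion crosses a circle as soon as it touches it.
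\end{proof}

\begin{corollary}[Loops]\label{cor:loops}
There is an absolute constant $p_0>0$ with the following properties. Fix $r<1$ and $0<\rho<1-r$. There is $\eps>0$ such that, for large $N$ and all $|z|\le r$:
\begin{enumerate}
\item[(i)] From any vertex of $B(z,\rho/2)$, the walk surrounds this disk before leaving $B(z,\rho)$ with probability at least $p_0$. If $q\ge0$ is harmonic for the walk in $B(z,\rho)$, then $q(v')\ge p_0q(v)$ for $v,v'\in B(z,\rho/2)$.
\item[(ii)] From any vertex of $B(z,\eps)$, the walk surrounds this disk before leaving $B(z,\rho)$ with probability at least $1-\rho$.
\end{enumerate}
\end{corollary}
\begin{proof}
Brownian motion makes such loops, with a self-crossing that survives small perturbations. Theorem~\ref{thm:BM} and compactness transfer this to the walk. For the inequality, take a path from $v$ out of $B(z,\rho)$ along which $q\ge q(v)$. By planarity a surrounding loop meets this path at a vertex. Apply optional stopping to the walk from $v'$.
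\end{proof}

\section{Counting roots}\label{sec:4}

We show that, at most times $N$, the slope of the walk hardly moves once the walk is close to the boundary. The proof compares the mean of $|y|^{3/2}$ at the endpoints of the discrete and continuous walks. This function is strictly convex and homogeneous, and the next lemma makes it integrable.

\begin{lemma}[A slope bound]\label{lem:slope}
If $N\ge1$ and $m$ is active at $x$ for $F_N$, then $|y_m|\le Cd(x)^{-1/2}$. Also $|\nabla u(x)|\le Cd(x)^{-1/2}$.
\end{lemma}
\begin{proof}
Let $L=\operatorname{diam}\Omega$. Write slopes as $(n_1,n_2)$ in an orthonormal frame whose first vector is the inward normal at a boundary point nearest to $x$. If $n_1\ge0$, then $b_n+n\cdot x\le n_1d(x)+|n_2|L$.

Put $t=\sqrt{(N+1)Ld(x)}$. The rectangle $[0,t/d(x)]\times[0,t/L]$ has area $N+1$, so one of its translates contains $N+1$ lattice points. Subtracting the one with least first coordinate gives $N+1$ slopes with $b_n+n\cdot x\le2t$. One of them is a root. Thus $F_N(x)\le2t$, and \eqref{eq:finite} gives the first bound. The second follows by Lemma~\ref{lem:cells}.
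\end{proof}

Let $z_t$ be Brownian motion in $\D$ up to its exit time, and put $Y_t=\nabla u(\Psi(z_t))$. By \eqref{eq:harmonic}, $Y$ is a local martingale.

\begin{lemma}[The continuous endpoint]\label{lem:Y}
From every starting point, $Y_t$ converges almost surely at the exit time to a point $Y_\infty\in\R^2\setminus\Omega^*$, whose law has no atoms. If $\Psi(z_0)$ is uniform in $\Omega$, then
\begin{equation}\label{eq:alpha}
 \alpha:=\E|Y_\infty|^{3/2}=\frac74\int_\Omega|\nabla u|^{3/2}\,dx<\infty .
\end{equation}
\end{lemma}
\begin{proof}
Take the uniform start. Let $Y^\eps$ be the value of $Y$ when $\Psi(z_t)$ is first outside the smooth domain $\Omega_\eps=\{u>\eps\}$. For smooth $\chi$, let $H$ be the $\Delta_g$-harmonic function in $\Omega_\eps$ with boundary values $\chi(\nabla u)$. Green's formula with $\Delta_gu=-2$, followed by the divergence theorem, gives
\[
 \int_{\Omega_\eps}H
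 =-\frac12\int_{\partial\Omega_\eps}\chi(\nabla u)\,g^{-1}\nabla u\cdot\nu
 =\int_{\Omega_\eps}\Bigl(\chi(\nabla u)+\tfrac12\nabla u\cdot\nabla\chi(\nabla u)\Bigr).
\]
Therefore
\[
 \E\chi(Y^\eps)=\int_\Omega\chi(\nabla u)+\frac12\int_{\Omega_\eps}\nabla u\cdot\nabla\chi(\nabla u).
\]
For $\chi=\sqrt{1+|y|^2}$ this is bounded in $\eps$, by Lemma~\ref{lem:slope}. Doob's inequality shows that the paths of $Y$ are bounded, so they converge. The limit lies outside $\Omega^*$ because $z_t$ leaves every compact set.

For $\chi\in C_c^\infty$ we get $\E\chi(Y_\infty)=\int_{\Omega^*}(\chi+\frac12y\cdot\nabla\chi)\,dy$. Apply this to $\chi(\sqrt t\,y)$ and integrate over $t\in(0,1)$. With $U$ an independent uniform variable on $(0,1)$,
\[
 \E\chi(\sqrt U\,Y_\infty)=\int_{\Omega^*}\int_0^1\frac{d}{dt}\bigl(t\chi(\sqrt t\,y)\bigr)\,dt\,dy=\int_{\Omega^*}\chi .
\]
So $\sqrt U\,Y_\infty$ is uniform in $\Omega^*$. This excludes atoms and gives \eqref{eq:alpha}, since $\E U^{3/4}=4/7$. The probabilities of divergence and of a given limit are nonnegative harmonic functions of $z_0$. They vanish almost everywhere, hence everywhere.
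\end{proof}

For a fixed roof, the \emph{area start} chooses $Z_0=m$ with probability $|C_m|$. With this start, put
\[
 \alpha(F_N)=\E\bigl[\,|y_{Z_\tau}|^{3/2}\bigm|F_N\bigr].
\]
Let $\sigma_r$ be the first step by which the drawn walk has met $\{|z|\ge r\}$, or $\tau$ if that comes first. Write $y(k)=y_{Z_k}$. For a convergent sequence, Theorem~\ref{thm:BM}, Lemma~\ref{lem:Y} and Fatou's lemma give
\begin{equation}\label{eq:fatou}
 \liminf_{r\to1}\,\liminf_{N}\ \E|y(\sigma_r)|^{3/2}\ge\alpha .
\end{equation}
Since $|y(k)|^{3/2}$ is a submartingale, $\liminf_N\alpha(F_N)\ge\alpha$.

\begin{definition}\label{def:regular}
A convergent sequence is \emph{regular} if $\alpha(F_N)\to\alpha$.
\end{definition}

\begin{proposition}[Most times are regular]\label{prop:count}
For the random roofs, $\alpha(F_N)\to\alpha$ in probability along a deterministic set $\mathcal N$ of density one.
\end{proposition}
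\begin{proof}
By Proposition~\ref{prop:avalanche} and Wilson's theorem, the new element of $S_{N+1}$ has the law of $Z_\tau$ under the area start. Since $S_1=\{0\}$,
\[
 \E\sum_{m\in S_M}|m|^{3/2}=\sum_{N=1}^{M-1}N^{3/4}\,\E\alpha(F_N).
\]
We evaluate the left side using the marks. Let $m_M\in S_M$ be the slope whose mark is $X_1$. By exchangeability, the left side is $M\,\E|m_M|^{3/2}$. The slope $m_M$ is active at $X_1$, so $m_M/\sqrt M\to\nabla u(X_1)$ almost surely. Lemma~\ref{lem:slope} supplies the integrable majorant $Cd(X_1)^{-3/4}$. By \eqref{eq:alpha}, the left side is $(\frac47\alpha+o(1))M^{7/4}$. Hence
\[
 \sum_{N<M}N^{3/4}\bigl(\E\alpha(F_N)-\alpha\bigr)=o(M^{7/4}).
\]
The almost sure bound $\liminf\alpha(F_N)\ge\alpha$ gives $\E(\alpha-\alpha(F_N))_+\to0$. The same estimate therefore holds with the summand $N^{3/4}\E|\alpha(F_N)-\alpha|$. It follows that $\E|\alpha(F_N)-\alpha|\to0$ along a set of density one.
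\end{proof}

\begin{proposition}[No motion at the boundary]\label{prop:still}
For a regular sequence, vertices $v_N\to z\in\D$, and $\eta>0$,
\[
 \lim_{r\to1}\limsup_N\ \PP_{v_N}\Bigl(\max_{\sigma_r\le k\le\tau}|y(k)-y(\sigma_r)|>\eta\Bigr)=0 .
\]
\end{proposition}
\begin{proof}
First use the area start. Put $\chi(y)=|y|^{3/2}$, and let $\sigma'$ be the first time after $\sigma_r$ at which the displacement exceeds $\eta$, or $\tau$ if there is none. The gap
\[
 \chi(y')-\chi(y)-\nabla\chi(y)\cdot(y'-y)
\]
is nonnegative, and is at least some $c(\eta,L)>0$ when $|y|\le L$ and $|y'-y|>\eta$. Take $y=y(\sigma_r)$ and $y'=y(\sigma')$. By \eqref{eq:martingale}, the linear term has mean zero and $\E\chi(y')\le\alpha(F_N)$. The probability in question is thus at most
\[
 \frac{\alpha(F_N)-\E\chi(y(\sigma_r))}{c(\eta,L)}+\frac{\alpha(F_N)}{L^{3/2}} .
\]
Let $N\to\infty$, then $r\to1$ using \eqref{eq:fatou}, and then $L\to\infty$.

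For $r$ near one, the probability is a harmonic function of the starting vertex in a fixed disk around $z$. By Corollary~\ref{cor:loops}(i), its value at $v_N$ is at most $C_z$ times its value for the area start.
\end{proof}

\section{The limiting forest}\label{sec:5}

Appendix~\ref{sec:A} gives convergence of Wilson's algorithm when the walks are stopped on an interior circle. We use Proposition~\ref{prop:still} to remove this truncation.

Fix a regular sequence and vertices $v_j^N\to z_j$, where $z_1,\ldots,z_k\in\D$ are distinct. Let $\gamma_j^N$ be the forest path from $v_j^N$ until it reaches a root or one of $\gamma_1^N,\ldots,\gamma_{j-1}^N$. Let $\Pi_N$ be the partition of the indices according to the trees containing the $v_j^N$.

\begin{theorem}[Conformal invariance]\label{thm:forest}
With the notation of Definition~\ref{def:forest},
\[
 \bigl(\gamma_1^N\cup\partial\D,\ldots,\gamma_k^N\cup\partial\D,\ \Pi_N\bigr)
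 \longrightarrow
 \bigl(\gamma_1\cup\partial\D,\ldots,\gamma_k\cup\partial\D,\ \Pi(z_1,\ldots,z_k)\bigr)
\]
in law.
\end{theorem}
\begin{proof}
\emph{Separate the tails.} Take independent walks from the $v_j^N$, each run until it reaches a root. Call the part of a walk from step $\sigma_r$ onward its $r$-tail. By Theorem~\ref{thm:BM}, Lemma~\ref{lem:cells} and Proposition~\ref{prop:still}, the sets of points $y_m$ visited by the walks and by their tails converge jointly in law. The limits are the corresponding closed ranges of independent processes $Y^j$.

As $r\to1$, the $r$-tail of $Y^j$ shrinks to $Y^j_\infty$. By Lemma~\ref{lem:Y}, this point is almost surely outside $\Omega^*$ and different from the other endpoints. It therefore has positive distance from every compact subset of $\Omega^*$ and from the other ranges. Given $r_0<1$, we can thus choose $r_1\in(r_0,1)$ and then $r\in(r_1,1)$ so that, for large $N$, with probability at least $r_0$:
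\begin{enumerate}
\item[(a)] each $r_1$-tail avoids $r_0\overline\D$ and shares no vertex with any other walk;
\item[(b)] each $r$-tail avoids $r_1\overline\D$.
\end{enumerate}

\emph{Compare the algorithms.} Use these walks in Wilson's algorithm and in its truncation at radius $r$. Assume (a) and (b). We claim that the two algorithms give the same partition, and that their $j$th paths differ only by parts of the $r_1$-tail of walk $j$.

Suppose this holds before index $j$. By (a), walk $j$ meets the earlier paths at the same time in both versions, and can do so only before $\sigma_{r_1}$. If it meets them, the new path and its block agree. If it does not, it opens a new block in both versions, since its root is visited by no other walk. The two loop erasures then agree up to the first vertex of the truncated one that is visited at or after step $\sigma_r-1$. By (b) and the smallness of edges, this vertex lies outside $r_1\overline\D$. Everything following it in either loop erasure is traversed after step $\sigma_{r_1}$. This proves the claim.

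The two algorithms thus have the same partition and the same paths inside $r_0\D$. By Proposition~\ref{prop:trunc}, the truncated output converges to the continuum forest in $r\D$. That forest is a dilation of the forest in $\D$ with points $z_j/r$, whose law is continuous in the points by the same proposition. Let $r_0\to1$.
\end{proof}

\begin{corollary}[Sizes and areas]\label{cor:sizes}
Along a regular sequence, the conditional laws of $s_{N+1}$ and $A_{N+1}$ given $F_N$ converge to a law with moments \eqref{eq:moments}.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:avalanche}, the $k$th moment of $A_{N+1}$ is the probability that $k+1$ independent vertices, each chosen by the area start, lie in one tree. For $s_{N+1}$, choose $k$ of these vertices uniformly in $S_N$ instead; the error is $O(k/N)$. In both cases, Lemma~\ref{lem:cells} shows that the vertices converge in law to the $\Phi$-images of independent uniform points. Theorem~\ref{thm:forest} gives convergence of the moments, which determine a law on $[0,1]$.
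\end{proof}

\section{Small avalanches}\label{sec:6}

An avalanche started at $z\in\D$ is unlikely to be much smaller than $\Psi(B(z,(1-|z|)/2))$. This gives the upper bound in Theorem~\ref{thm:power}, once we know how $\Psi$ distorts area. The lower bound follows by counting trees. Let $J$ be the Jacobian of $\Psi$, and put
\[
 R(z)=(1-|z|)^2J(z).
\]

\begin{lemma}[Distortion of area]\label{lem:jac}
If $\partial\Omega$ is smooth with positive curvature, then $J\asymp1$. If $\Omega$ is a polygon, there are finitely many distinct points $w_j\in\partial\D$ such that
\[
 J(z)\asymp(1-|z|)\prod_j|z-w_j|^{-2}.
\]
In both cases $\int_{\{R\le s\}}J\le Cs^\beta$.
\end{lemma}
\begin{proof}
In the smooth case $u\in C^\infty(\overline\Omega)$~\cite{CNS84}. Hence $\zeta$ maps $\overline\Omega$ diffeomorphically onto a smooth closed Jordan domain. The Kellogg--Warschawski theorem \cite[Chapter~3]{Pom92} gives $J\asymp1$, and the last assertion follows. Now let $\Omega$ be a polygon.

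\emph{The gradient is infinite on the sides.} Suppose $\nabla u$ stays bounded along a sequence tending to an interior point of a side. Choose coordinates in which this side lies in $\{x_2=0\}$ and $x_2>0$ in $\Omega$. A limit of tangent planes gives $u\le Cx_2$. Fix a short interval $I$ inside the side, and put $Q=I\times(\eps,2\eps)$. Concavity and $0\le u\le C\eps$ give $\int_Q|\partial_{11}u|\le C\eps^2$. Since $\partial_{11}u\,\partial_{22}u\ge1$, Cauchy--Schwarz gives $\int_Q|\partial_{22}u|\ge c$. Summing over dyadic $\eps$ shows that $\int_I\partial_2u(x_1,\eps)\,dx_1\to\infty$. This contradicts $\partial_2u\le u/x_2\le C$.

\emph{The boundary values of $\Psi$.} By \eqref{eq:harmonic}, $\Psi$ is a bounded harmonic map. Its limit along Brownian motion lies in $\partial\Omega$. It is almost surely a vertex, because $Y_\infty$ is finite. Thus the boundary function of $\Psi$ takes vertex values almost everywhere.

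Also, $\Psi$ is a locally uniform limit of conformal parametrizations of the domains $(\Omega_\eps,g)$. Their boundary functions trace convex curves of bounded length. By Helly's theorem, the boundary function of $\Psi$ has bounded variation. It is therefore a step function, with jumps at finitely many points $w_j$.

\emph{The Jacobian.} We follow the standard analysis of such maps~\cite{SS89}. The functions $f_1=\partial_z\Psi$ and $f_2=\overline{\partial_{\bar z}\Psi}$ are rational, with simple poles exactly at the $w_j$. In $\D$ we have $J=|f_1|^2-|f_2|^2>0$. On the arcs between the $w_j$, the tangential derivative of $\Psi$ vanishes, so $|f_1|=|f_2|$. The normal derivative is nonzero by Hopf's lemma, so $f_1\ne0$ there. Hence $|f_1|\asymp\prod_j|z-w_j|^{-1}$, and $f_2/f_1$ is a nonconstant finite Blaschke product. Thus $1-|f_2/f_1|^2\asymp1-|z|$, which proves the formula for $J$.

Finally, consider the points at distance comparable to $t$ from the nearest $w_j$. There $R\le s$ forces $1-|z|\le C(st^2)^{1/3}$. Their contribution to the integral is at most $Ct\,(st^2)^{2/3}t^{-2}=Cs^{2/3}t^{1/3}$. Sum over dyadic $t\le2$.
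\end{proof}

For the rest of the section, fix one regular sequence. The area of a tree is the total area of its cells in $\Omega$.

\begin{lemma}[Trees are not thin]\label{lem:thin}
There is $c>0$ such that, for vertices $v_N\to z\in\D$ and every integer $k\ge1$,
\[
 \limsup_N\ \PP\bigl(\text{the tree of }v_N\text{ has area less than }cR(z)/k\bigr)\le e^{-ck}.
\]
\end{lemma}
\begin{proof}
Put $\delta=1-|z|$. By Lemma~\ref{lem:jac}, $J\asymp J(z)$ on $B(z,\delta/2)$. Condition on the forest path $\gamma$ from $v_N$ to its root. It leaves this disk. Choose disjoint disks $B_1,\ldots,B_k$ of radius $\delta/(7k)$, centered on $\gamma$ at distances $i\delta/(3k)$ from $z$.

Generate the rest of the forest by Wilson's cycle popping~\cite{Wil96}. Each remaining raised vertex has an independent stack of steps, and cycles formed by the top steps may be removed in any order. First remove all cycles contained in each $B_i$. Let $V_i$ consist of the vertices whose top steps then lead to $\gamma$ within $B_i$, including the vertices of $\gamma$ in $B_i$. These steps never lie in a cycle again, so $V_i$ belongs to the tree of $v_N$.

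The sets $V_i$ depend on disjoint families of stacks and are independent. A vertex belongs to $V_i$ with the probability that its walk hits $\gamma$ before leaving $B_i$. On the concentric disk of half the radius this is at least $p_0$, by Corollary~\ref{cor:loops}(i). So for large $N$, the cells of $V_i$ have total area at most $CR(z)/k^2$ and mean total area at least $c'R(z)/k^2$. Apply Hoeffding's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
\emph{The upper bound.} Integrate Lemma~\ref{lem:thin} over the starting point, with $k=\lfloor cR(z)/s\rfloor$. Corollary~\ref{cor:sizes} and Lemma~\ref{lem:jac} give
\[
 \PP(\A<s)\le C\int_\D e^{-c'R(z)/s}J(z)\,dz\le Cs^\beta .
\]

\emph{The lower bound.} Put $n(s)=\E[\A^{-1};\A\ge s]$. Since $\beta<1$, the upper bound gives $n(s)\le Cs^{\beta-1}$. An avalanche selects a tree with probability equal to its area. The expected number of trees of area at least $s$ is therefore $\E[A_{N+1}^{-1};A_{N+1}\ge s]$, and its upper limit is at most $n(s)$.

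Fix a closed arc of $\partial\D$, avoiding the $w_j$ in the polygonal case. Divide it into $k$ equal arcs $I_i$, with $k$ large. Let $z_i$ lie at distance $1/k$ from the circle, on the radius through the middle of $I_i$. Then $R(z_i)\asymp k^{-1/(1-\beta)}$.

By Proposition~\ref{prop:trunc}, the foot of the block of $z_i$ is distributed by harmonic measure from $z_i$. It lies in $I_i$ with probability at least a constant $c_1>0$. Indices for which this happens belong to distinct blocks. By Theorem~\ref{thm:forest}, vertices tending to the $z_i$ meet at least $c_1k-o(1)$ trees on average. By Lemma~\ref{lem:thin}, if $c_2$ is small enough, on average at most $c_1k/2+o(1)$ of these trees have area below $c_2k^{-1/(1-\beta)}$.

It follows that $n(s)\ge c\,s^{\beta-1}$ for small $s$. For a sufficiently large constant $L$,
\[
 \PP(s\le\A<Ls)\ge s\bigl(n(s)-n(Ls)\bigr)\ge\bigl(c-CL^{\beta-1}\bigr)s^\beta\ge\tfrac12c\,s^\beta .\qedhere
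\]
\end{proof}

\appendix
\section{Loop erasure in an interior disk}\label{sec:A}

This appendix follows the method of~\cite{LSW,YY11}. It uses only planarity and the results of Section~\ref{sec:3}. Fix a convergent sequence and $r<1$. In the \emph{truncated algorithm}, each walk stops when its drawn curve meets an earlier path or the circle of radius $r$. In the second case it opens a new block. The \emph{foot} of a block, discrete or continuous, is the point where its first path meets the circle.

\begin{proposition}\label{prop:trunc}
Let $v_j^N\to z_j$, with $z_1,\ldots,z_k\in r\D$ distinct. The paths, feet and partition of the truncated algorithm converge jointly in law to those of the continuum forest in $r\D$. This limit law is continuous in $(z_1,\ldots,z_k)$. The foot of the block of $z_j$ is distributed by harmonic measure from $z_j$.
\end{proposition}

Removing the earlier paths from $r\D$ leaves a simply connected slit domain. Let $D_N$ be any such domains containing a fixed disk around $z$, let $v_N\to z$, and stop walks on $\partial D_N$. Let $\varphi_N:D_N\to\D$ be conformal, with $\varphi_N(v_N)=0$ and $\varphi_N'(v_N)>0$. We use two standard estimates, uniform in $N$; see~\cite{Pom92}.
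\begin{itemize}
\item (Beurling) Connected subsets of $D_N$ of small diameter have images of small diameter.
\item (Wolff) Given $\eta>0$ there is $\eps>0$ such that each point of $\partial\D$ is the center of a circular crosscut, of radius in $(\eps,\eta)$, whose preimage has length less than $\eta$.
\end{itemize}
The complement of $D_N$ is connected. So by Corollary~\ref{cor:loops}(ii), a walk close to $\partial D_N$ is stopped nearby with high probability.

\begin{lemma}\label{lem:image}
If $\varphi_N(w_N)\to w\in\overline\D$, the image of the walk from $w_N$ converges to Brownian motion from $w$ stopped on $\partial\D$.
\end{lemma}
\begin{proof}
Pass to a subsequence along which $\varphi_N^{-1}$ converges locally uniformly to a univalent map. Theorem~\ref{thm:BM} and conformal invariance give the assertion until the image is within $\eps/2$ of the circle. To move by more than $2\eta$ after that, it must cross a crosscut from Wolff's estimate. The walk is then within $\eta$ of $\partial D_N$, so with high probability its remainder has small diameter. By Beurling's estimate, so does the image of the remainder.
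\end{proof}

\begin{lemma}[The Poisson kernel]\label{lem:poisson}
Let a vertex $o_N$ be the tip of a slit of $D_N$, and put $\xi_N=\varphi_N(o_N)$. Let $H_N(w)$ be the probability that the walk from $w$ stops at $o_N$. If $H_N(v_N)>0$, then uniformly for $|\varphi_N(w)|\le1/2$,
\[
 Q_N(w):=\frac{H_N(w)}{H_N(v_N)}=\operatorname{Re}\frac{\xi_N+\varphi_N(w)}{\xi_N-\varphi_N(w)}+o(1).
\]
\end{lemma}
\begin{proof}
Work in the image, along a subsequence with $\xi_N\to\xi$. Fix a small $\rho>0$ and a vertex $w$ outside $B(\xi,3\rho)$ with $Q_N(w)>0$. By the maximum principle, some path from $w$ to $\xi_N$ has $Q_N\ge Q_N(w)$ at all its vertices.

Run two independent walks from $v_N$. By Lemma~\ref{lem:image}, with probability at least $c_\rho>0$ they cross each other in the annulus $B(\xi,2\rho)\setminus B(\xi,\rho)$ and then follow it to $\partial\D$ in opposite directions. Together they separate $w$ from $\xi_N$, so one of them meets the path at a vertex. A single walk therefore meets it with probability at least $c_\rho/2$. Optional stopping gives $Q_N(w)\le2/c_\rho$.

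The same path and Corollary~\ref{cor:loops}(ii) show that $Q_N$ is asymptotically equicontinuous on compact sets. Let $Q$ be a subsequential limit. By Lemma~\ref{lem:image}, it has the mean value property. By that lemma and the bound just proved, it tends to zero at every point of $\partial\D\setminus\{\xi\}$. Since $Q\ge0$ and $Q(0)=1$, it is the Poisson kernel at $\xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trunc}]
Argue by induction on the number of paths. By Skorokhod representation, assume that the earlier paths converge almost surely, and condition on them. The slit domains $D_N$ converge in the Carath\'eodory sense to the continuum slit domain $D$. Thus $\varphi_N^{-1}\to f$ locally uniformly, where $f:\D\to D$ is conformal and extends continuously to $\overline\D$.

\emph{The driving function.} Traverse the next loop-erased path $\gamma^N$ backward, from its exit point to $v_N$. Parametrize its $\varphi_N$-image by capacity. Let $g_t$ be the radial Loewner maps, with $g_t'(0)=e^t$, and let $\xi^N_t\in\partial\D$ be the driving function. Fix $t_*<\infty$. Up to time $t_*$ the slit domains contain a fixed disk. Beurling's estimate and \cite[Lemma~2.1]{LSW} show that one edge changes $t$ and $\xi^N_t$ by $o(1)$, uniformly.

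Given the path up to a vertex $o$, the remainder is the loop erasure of a walk from $v_N$ in the slit domain, conditioned to stop at $o$ \cite[Lemma~3.2]{LSW}. Let $G$ be the Green function of that domain and $p$ the transition kernel. The next vertex is $x$ with probability $G(v_N,x)p(x,o)/H_N(v_N)$, and the next value of $Q_N(w)$ is $G(w,x)/G(v_N,x)$. Summing over $x$ shows that $Q_N(w)$ is a martingale, for $w$ in a small fixed disk about $z$.

Lemma~\ref{lem:poisson} holds for every sequence of slit domains, and hence uniformly. With $w'=\varphi_N(w)$, this martingale is therefore within $o(1)$ of
\[
 \operatorname{Re}\frac{\xi^N_t+g_t(w')}{\xi^N_t-g_t(w')}
 =\operatorname{Re}\bigl(1+2e^t\,\overline{\xi^N_t}\,w'+\cdots\bigr).
\]
Take the first Fourier coefficient on a small fixed circle of points $w'$, using nearest vertices. We find that $e^t\,\overline{\xi^N_t}$ is uniformly within $o(1)$ of a bounded martingale on $[0,t_*]$. Since $|\xi^N_t|=1$, stopping times $\sigma\le\sigma'\le\sigma+\eps$ in this interval satisfy
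\[
 \E|\xi^N_{\sigma'}-\xi^N_\sigma|^2\le2(e^\eps-1)+o(1).
\]
Aldous's criterion gives tightness, and every limit $\xi_t=e^{i\vartheta_t}$ is continuous. Moreover $e^{t-i\vartheta_t}$ is a martingale. By It\^o's formula, $\vartheta$ is a local martingale with quadratic variation $2t$. Lemma~\ref{lem:image} makes $\xi_0$ uniform. So $\xi$ drives a radial $\SLE_2$ started from harmonic measure. Let $\gamma$ be its image under $f$.

\emph{The path and its block.} When the image of the walk first comes close to $\partial\D$, the walk is with high probability close to its exit point, and its image is close to $\xi^N_0$. Hence the exit point converges jointly to $f(\xi_0)$.

Convergence of driving functions gives Carath\'eodory convergence of $D_N\setminus\gamma^N[0,t_*]$ to $D\setminus\gamma[0,t_*]$. So every point of $\gamma[0,t_*]$ is a limit of points of $\gamma^N$, and all limit points of $\gamma^N[0,t_*]$ lie in $\gamma\cup\partial D$. A walk close to $\partial D$ stops nearby, so the only limit point on $\partial D$ is $f(\xi_0)$. By Koebe's theorem, $\gamma^N[0,t_*]$ comes within $Ce^{-t_*}$ of $v_N$. For large $t_*$, the walk is unlikely to return this close after leaving a given neighborhood of $z$, because Brownian motion does not hit points. The rest of $\gamma^N$ then stays in that neighborhood. Thus $\gamma^N\to\gamma$ in the Hausdorff metric.

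The earlier continuum trees are disjoint compact sets which meet the circle only at their feet. Almost surely $f(\xi_0)$ is not one of these feet. Convergence of the exit point therefore gives convergence of the partition, and completes the induction.

The convergence holds for every choice of approximating vertices, so a diagonal argument gives continuity of the limit law. By Wilson's theorem, the truncated forest does not depend in law on the order of the vertices. Taking $v_j^N$ first shows that its foot is distributed as the exit point of a walk. Theorem~\ref{thm:BM} gives the last assertion.
\end{proof}

\end{document}
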